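\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof.\ }}{\hfill$\square$\medskip}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\Sph{{\cal S}}
\def\d{{\rm d}}
\def\db{\bar\partial}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\dist{\mathop{\rm dist}}
\def\FS{\omega_{\rm FS}}
\def\le{\leqslant}
\def\ge{\geqslant}
\begin{document}
\title{Special Lagrangian cones of bounded density,\\
and a Castelnuovo bound for pseudoholomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

{\it Special Lagrangian $3$-folds (SL\/ $3$-folds)} in Calabi--Yau
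3-folds, and {\it associative $3$-folds} in $G_2$-manifolds, are
calibrated submanifolds whose singular points are modelled on cones.
Such a cone $C$ meets the unit sphere in a compact surface $\Sigma$,
its {\it link}, and has {\it density}
$\Theta={\rm Area}(\Sigma)/4\pi$. The density is bounded in terms of
the homology class of the 3-fold. This paper shows that the density in
turn bounds the topology of the link.

Joyce \cite{Joyc} developed the analysis of SL submanifolds near a
conical singularity with a {\it given\/} cone. To use it in
compactifying moduli spaces, one needs to know how complicated the
cones in a fixed homology class can be. Haskins \cite{Hask} studied
this when $\Sigma$ is a torus. Links of arbitrarily large genus exist,
by Haskins and Kapouleas \cite{HaKa}, and can be embedded, by Heller,
Pedit and Ouyang \cite{HPO}. As far as we know, no bound on the genus
in terms of the density has been proved. Minimality alone cannot give
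one, since Lawson's minimal surfaces $\xi_{g,1}$ in $\Sph^3$
\cite{Laws} have genus $g$ and area less than $8\pi$.

The links of SL and associative cones are {\it pseudoholomorphic
curves} in $\Sph^6$. So our problem is a case of a general question,
raised by Doan and Walpuski \cite{DoWa}: {\it in a compact almost
complex manifold, does a bound on the area of a simple
pseudoholomorphic curve imply a bound on its genus?}

For projective manifolds this is Castelnuovo's classical inequality. In
dimension four the adjunction formula \cite{McDu,MiWh} bounds the genus
in each homology class, and in dimension at least eight the index
formula does so for {\it generic\/} $J$. In dimension six, Doan and
Walpuski obtain a bound when $J$ satisfies a rigidity condition. By
Wendl \cite{Wend}, this covers generic $J$ on symplectic Calabi--Yau
6-manifolds. Their proof is by compactness and gives no explicit bound.
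Related ideas prove the Gopakumar--Vafa finiteness conjecture
\cite{DIW}. None of these results applies to a given, non-generic $J$
in dimension six or more, such as that of $\Sph^6$.

We answer the question for {\it every\/} $J$, in every dimension. Our
main result, Theorem \ref{main}, is that a compact almost Hermitian
manifold has a constant $A>0$ such that every simple pseudoholomorphic
curve of genus $g$ and area $a$ satisfies
\begin{equation}
g\le(Aa-1)^2.
\label{e1}
\end{equation}
No symplectic form is needed, $A$ is controlled by the $C^1$ norm of
$J$, and the exponent 2 is optimal. The theorem also bounds the number
of singular points, and gives a {\it B\'ezout inequality\/} for the
intersections of two curves. For $\Sph^6$ we may take $A=1/\pi$. So the
link of an SL or associative cone of density $\Theta$ has genus at most
$(4\Theta-1)^2$.

Our local analysis resembles \cite[\S 5]{Joyc}. There the difference between
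a singular SL submanifold and its cone is shown to satisfy a linear,
dilation-invariant equation, up to an error which gains a power of the
distance $r$ to the singular point. One then rescales, and improves the
{\it rate\/} of the difference step by step until a homogeneous
solution intervenes. We study the difference between two
sheets of the {\it same\/} curve, regarded as a function on
$\Sigma\times\Sigma$, with the diagonal as the singular set. The gain
of one power of $r$ means that the direction of the difference is
holomorphic up to a {\it bounded\/} error, however close the sheets are.

To pass from this local estimate to \eqref{e1} we use the
self-intersection of the diagonal. For integrable $J$ this is a
classical device: see Lazarsfeld \cite[\S 1.5, \S 5.4]{Laza}, and Hwang
and To \cite{HwTo} for an analytic version. The analytic version uses
plurisubharmonic functions with logarithmic poles. Rosay \cite{Rosa}
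showed that for nonintegrable $J$ these need not exist, even along a
curve. We use instead a closed 2-form which is not of type $(1,1)$, but
whose square is still nonnegative. Bellettini \cite{Bell} earlier used
the projectivized direction from a fixed point to study tangent cones
of pseudoholomorphic currents.

Section \ref{s2} recalls what we need about curves and cones. In
\S\ref{s3} we study the difference between two sheets, and in
\S\ref{s4} we integrate over $\Sigma\times\Sigma$. The main theorem is
proved in \S\ref{s5}, and applied to calibrated singularities in
\S\ref{s6}. All manifolds, maps and almost complex structures are
smooth, and $c,c'$ denote positive constants which may change from line
to line.

\section{Pseudoholomorphic curves and calibrated cones}
\label{s2}

We define the invariants of curves which we shall estimate in
\S\ref{s21}, and relate curves in $\Sph^6$ to cones in \S\ref{s22}.

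\subsection{Simple curves and their singular points}
\label{s21}

\begin{dfn} An {\it almost Hermitian manifold\/} $(M,J,h)$ is a
manifold $M$ with an almost complex structure $J$ and a $J$-invariant
Riemannian metric $h$. We write $\omega(v,w)=h(Jv,w)$, and do not
assume $\d\omega=0$.

A {\it curve\/} in $M$ is a nonconstant map $u:\Sigma\to M$ from a
compact, connected Riemann surface $(\Sigma,j)$ with
$\d u\circ j=J\circ\d u$. Then $u^*\omega(\xi,j\xi)=|\d u(\xi)|_h^2$,
and the {\it area\/} of $u$ is $\int_\Sigma u^*\omega$. We call $u$
{\it simple\/} if it does not factor through a holomorphic branched
cover of degree greater than one.
\label{curves}
\end{dfn}

The next result combines unique continuation with the work of Micallef
and White \cite{MiWh}. See McDuff and Salamon
\cite[\S 2.3--\S 2.5 \& App.~E]{McSa}.

\begin{thm} Let\/ $u_1:\Sigma_1\to M$ and\/ $u_2:\Sigma_2\to M$ be
simple curves, which either are the same curve or have different
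images.
\begin{itemize}
\item[{\rm(a)}] At each\/ $p\in\Sigma_1$, the map $u_1-u_1(p)$ vanishes
to a finite order $Q_p\ge1$ in local coordinates. All but finitely many
$p$ have $Q_p=1$.
\item[{\rm(b)}] Let\/ $Z$ be the set of\/
$(p,q)\in\Sigma_1\times\Sigma_2$ with\/ $u_1(p)=u_2(q)$, omitting the
diagonal if the curves are the same. Then $Z$ is finite.
\end{itemize}
\label{finite}
\end{thm}

We count the points of $Z$ according to how fast the two sheets
approach each other.

\begin{dfn} For $(p,q)\in Z$, the {\it rate\/} $\mu(p,q)$ is the
supremum of the integers $k\ge1$ for which there are holomorphic
coordinates centred at $p$ and at $q$ with
\begin{equation}
\dist\bigl(u_1(\zeta),u_2(\zeta)\bigr)=O\bigl(|\zeta|^k\bigr)
\quad\text{as $\zeta\to0$.}
\label{e2}
\end{equation}
Clearly $\mu(p,q)\ge1$. For curves with different images, and for a
single curve $u$, we define respectively
\[
I(u_1,u_2)=\sum_{(p,q)\in Z}\mu(p,q),\qquad
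\delta(u)=\frac12\sum_{(p,q)\in Z}\mu(p,q).
\]
We also write $b(u)=\sum_{p\in\Sigma}(Q_p-1)$ for the number of branch
points, with multiplicity.
\label{rates}
\end{dfn}

\subsection{Special Lagrangian and associative cones}
\label{s22}

Let $\times$ be the cross product on $\R^7$. It is bilinear and
antisymmetric, with $|x\times y|\le|x|\,|y|$. The 3-form
$\varphi(x,y,z)=\langle x\times y,z\rangle$ is a calibration, and the
integral currents which it calibrates are called {\it associative}
\cite[\S IV]{HaLa}. There is a splitting $\R^7=\R\oplus\C^3$ in which
$\varphi|_{\C^3}=\Re(\d z_1\wedge\d z_2\wedge\d z_3)$. Thus SL currents
in $\C^3$ are associative.

The formula $Jv=x\times v$ for $v\in T_x\Sph^6$ makes the unit sphere
almost Hermitian. The cone on an oriented surface in $\Sph^6$ is
associative exactly when the tangent planes of the surface are complex
lines, with their complex orientation. Singular links are described by
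the regularity theorem of De Lellis, Spadaro and Spolaor \cite{DSS},
proved in the SL case by Bellettini and Rivi\`ere \cite{BeRi}. See
\cite{DoWa} for its formulation in terms of curves.

\begin{thm} Let\/ $C$ be an associative integral current in $\R^7$
which is a cone, with\/ $\partial C=0$. Then the link of\/ $C$ is a
finite sum $\sum_im_i(u_i)_*[\Sigma_i]$, where the $m_i$ are positive
integers and the $u_i:\Sigma_i\to\Sph^6$ are simple curves with
distinct images.
\label{links}
\end{thm}

We call the $u_i$ the {\it components\/} of the link. If $u_i$ has area
$a_i$, then $C$ has density $\Theta=\sum_im_ia_i/4\pi$. Each
$a_i\ge4\pi$, by the monotonicity formula.

\section{The difference between two sheets}
\label{s3}

In \S\ref{s31} we construct a function on $M\times M$ which vanishes on
the diagonal and is nearly holomorphic. Section \ref{s32} describes the
zeroes of such functions. From now on $(M,J,h)$ is compact.

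\subsection{The linear equation and its error}
\label{s31}

For a map $f$ from an almost complex manifold with structure $j$ to
$\C^N$, write $\db f(\xi)=\frac12\bigl(\d f(\xi)+i\,\d f(j\xi)\bigr)$.

\begin{dfn} Fix an embedding $M\subset\R^N$. For $x\in M$, extend $J$
on $T_xM$ to an endomorphism $J_x$ of $\R^N$ which is zero on the
normal space. Regard $\R^N$ as the real part of $\C^N$, and define the
{\it difference map} $S:M\times M\to\C^N$ by
\begin{equation}
S(x,y)=(1-iJ_y)(x-y).
\label{e3}
\end{equation}
As $\Re S=x-y$, we have $|x-y|\le|S(x,y)|\le c|x-y|$.

Give $M\times M$ the almost complex structure $J\oplus J$. We call
$A>0$ {\it admissible\/} if, for all $x,y\in M$, $v\in T_xM$ and
$w\in T_yM$,
\begin{equation}
\bigl|\db S(v,w)\bigr|^2\le\pi A\,\bigl|S(x,y)\bigr|^2
\bigl(|v|_h^2+|w|_h^2\bigr).
\label{e4}
\end{equation}
\label{admissible}
\end{dfn}

\begin{prop} Admissible constants exist. One constant serves for any
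family of pairs $(J,h)$ in which the $J$ are bounded in $C^1$ and the
$h$ are uniformly equivalent. For $\Sph^6\subset\R^7$, the constant\/
$A=1/\pi$ is admissible.
\label{error}
\end{prop}

\begin{proof} Put $s=x-y$, and let $\partial_wJ$ be the derivative of
$y\mapsto J_y$ in the direction $w$. Then
$\d S(v,w)=(1-iJ_y)(v-w)-i(\partial_wJ)s$. Since $J_x^2v=-v$ and
$J_y^2w=-w$, we have
\[
(1-iJ_y)(Jv-iv)=(J_x-J_y)(v+iJv),\qquad(1-iJ_y)(Jw-iw)=0.
\]
Therefore
\begin{equation}
\d S(Jv,Jw)-i\,\d S(v,w)=(J_x-J_y)(v+iJv)
-(\partial_wJ+i\,\partial_{Jw}J)s.
\label{e5}
\end{equation}
The left hand side has norm $2|\db S(v,w)|$. As $M$ is a compact
embedded submanifold, $|J_x-J_y|\le c|s|$, where $c$ is controlled by
the $C^1$ norm of $J$. So the right hand side is
$O\bigl(|s|(|v|+|w|)\bigr)$. Since $|s|\le|S|$, the first two claims
follow.

On $\Sph^6$ we have $J_xv=x\times v$ for all $v\in\R^7$, and the right
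hand side of \eqref{e5} is $s\times(v+w)+i\,s\times(Jv+Jw)$. Its
squared norm is at most $4|s|^2(|v|^2+|w|^2)$. This gives \eqref{e4}
with $\pi A=1$.
\end{proof}

Now let $u_1,u_2$ be as in Theorem \ref{finite}. We write
\[
X=\Sigma_1\times\Sigma_2,\qquad
\kappa=u_1^*\omega+u_2^*\omega,\qquad
f_0(p,q)=S\bigl(u_1(p),u_2(q)\bigr).
\]
Then $X$ is a compact complex surface, with complex structure $j$. The
2-form $\kappa$ is closed whether or not $\omega$ is, since each term
is pulled back from a Riemann surface. Let $\Delta\subset X$ be the
diagonal if the curves are the same, and the empty set otherwise. The
zero set of $f_0$ is $\Delta\cup Z$, and by \eqref{e4} the map $f=f_0$
satisfies
\begin{equation}
\bigl|\db f(\xi)\bigr|^2\le\pi A\,|f|^2\,\kappa(\xi,j\xi)
\quad\text{for all $\xi\in TX$.}
\label{e6}
\end{equation}

\subsection{Rescaling, and improving rates}
\label{s32}

The error in \eqref{e6} disappears under dilation. In one variable the
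following lemma is classical, going back to Hartman and Wintner
\cite{HaWi}.

\begin{lem} Let\/ $f$ be a smooth\/ $\C^N$-valued function near $0$ in
$\C^2$, with coordinates $(\zeta,\eta)$. Suppose $|\db f|\le c|f|$ and\/
$|f|\le c(|\zeta|^k+|\eta|)$ for an integer $k\ge1$. Then there are
$e,e'\in\C^N$ such that
\[
f^t(\zeta,\eta):=t^{-k}f(t\zeta,t^k\eta)\longrightarrow
\zeta^ke+\eta e'\quad\text{in $C^\infty_{\rm loc}$ as $t\to0$.}
\]
The same holds, without $\eta$, for functions of\/ $\zeta$ alone.
\label{rescale}
\end{lem}

\begin{proof} Write $f=f(\zeta,0)+(\Re\eta)f_1+(\Im\eta)f_2$ with
$f_1,f_2$ smooth. As $f(\zeta,0)=O(|\zeta|^k)$, Taylor's theorem shows
that $f^t$ converges in $C^\infty_{\rm loc}$ to
$P(\zeta)+(\Re\eta)f_1(0)+(\Im\eta)f_2(0)$, where $P$ is a homogeneous
polynomial of degree $k$ in $\zeta,\bar\zeta$. For $t\le1$ we have
$|\db f^t|\le c't|f^t|$. So the limit is holomorphic.
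\end{proof}

We can now identify the rate $\mu$ geometrically, by the inductive
method of \cite[Th.~5.5]{Joyc}. The homogeneous solutions here are the
powers $\zeta^l$, and those which are tangent to the curve can be
removed by a change of coordinate.

\begin{prop} Let\/ $(p,q)\in Z$ with\/ $Q_p=Q_q=1$, and let\/ $D$ be
the image under $u_2$ of a small disc about\/ $q$. Let\/ $\zeta$ be a
holomorphic coordinate centred at\/ $p$. If\/
$\dist(u_1(\zeta),D)=O(|\zeta|^k)$ for an integer $k\ge1$, then
$\mu(p,q)\ge k$.
\label{improve}
\end{prop}

\begin{proof} Fix a holomorphic coordinate centred at $q$, and write
$x=u_2(0)$. Suppose $\phi$ is a germ of a biholomorphism with
$\phi(0)=0$ and $u_1-u_2\circ\phi=O(|\zeta|^l)$. This holds for $l=1$
with $\phi$ the identity. We show that if $l<k$, then $l$ can be
increased by one.

Let $P(\zeta)$ be the degree $l$ Taylor term of $u_1-u_2\circ\phi$.
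Lemma \ref{rescale}, applied to $f_0(\zeta,\phi(\zeta))$, gives
$(1-iJ_x)P(\zeta)=\zeta^le$ for some $e\in\C^N$. As
$\dist(u_1(\zeta),D)=O(|\zeta|^{l+1})$, the polynomial $P$ takes values
in $T_xD$. So $P(1)=\d u_2|_0(\lambda)$ for some $\lambda\in\C$. The
map $(1-iJ_x)\d u_2|_0$ is complex linear, and taking real parts gives
$P(\zeta)=\d u_2|_0(\lambda\zeta^l)$.

Hence $\tilde\phi=\phi+\lambda\zeta^l$ satisfies
$u_1-u_2\circ\tilde\phi=O(|\zeta|^{l+1})$. It is again a
biholomorphism, because $\d u_2\circ\d\tilde\phi=\d u_1\ne0$ at $0$. By
induction we reach $l=k$.
\end{proof}

\section{An inequality on $\Sigma_1\times\Sigma_2$}
\label{s4}

We use \eqref{e6} to produce a closed 2-form with nonnegative square in
\S\ref{s41}. After simplifying the zeroes of $f_0$ in \S\ref{s42}, we
compute the integral of this square in \S\ref{s43}.

\subsection{A positive 2-form}
\label{s41}

\begin{dfn} For a smooth map $f$ to $\C^N$, define a 1-form away from
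the zeroes of $f$ by
\[
\alpha_f=\frac{1}{2\pi}\,\frac{\Im\sum_n\bar f_n\,\d f_n}{|f|^2}.
\]
If $\lambda$ is a nonvanishing complex function then
$\alpha_{\lambda f}=\alpha_f+\d(\arg\lambda)/2\pi$. In particular,
$\alpha_f$ is unchanged when $f$ is multiplied by a positive function.
We have $\d\alpha_f=[f]^*\FS$, where $[f]$ is the induced map to
$\CP^{N-1}$, and $\FS$ is the Fubini--Study form, scaled so that a line
has area 1.
\label{alpha}
\end{dfn}

\begin{prop} Let\/ $f:X\to\C^N$ satisfy \eqref{e6} for a $2$-form
$\kappa$, and put\/ $\beta=A\kappa+\d\alpha_f$ away from the zeroes
of\/ $f$. Then $\beta(\xi,j\xi)\ge0$ for all\/ $\xi$, and\/
$\beta\wedge\beta\ge0$.
\label{positive}
\end{prop}

\begin{proof} Let $v,w$ be the components of $\d f(\xi),\d f(j\xi)$
orthogonal to the complex line $\C f$, and let $\langle\,,\rangle$ be
the real inner product. Then
\[
\d\alpha_f(\xi,j\xi)=\frac{\langle iv,w\rangle}{\pi|f|^2}
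=\frac{|w+iv|^2-|w-iv|^2}{4\pi|f|^2}
\ge-\frac{|\db f(\xi)|^2}{\pi|f|^2}\ge-A\kappa(\xi,j\xi).
\]
This is the first claim. It says that the $(1,1)$ part of $\beta$ is
semipositive. Write $\beta=\beta^{1,1}+\gamma+\bar\gamma$, with
$\gamma$ of type $(2,0)$. As $X$ has complex dimension two,
$\beta\wedge\beta=\beta^{1,1}\wedge\beta^{1,1}+2\gamma\wedge\bar\gamma$,
and both terms are nonnegative.
\end{proof}

We shall also need the degree of a Gauss map.

\begin{lem} Let\/ $\Sigma$ be a compact connected Riemann surface of
genus $g$, and\/ $V:T\Sigma\to\C^N$ a smooth map, complex linear on
each fibre. Suppose $V$ vanishes on only finitely many fibres, and that
at each of these points, in a holomorphic coordinate and the
corresponding trivialization, $t^{-l}V(t\zeta)\to\zeta^le$ in
$C^\infty_{\rm loc}$ for some $l\ge1$ and\/ $e\ne0$. Let\/ $b$ be the
sum of these orders $l$. Then
\[
\int_\Sigma[V]^*\FS=2g-2-b,
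\]
where the integral is the limit over complements of small discs about
the zeroes.
\label{gauss}
\end{lem}

\begin{proof} Take a nonzero meromorphic vector field $Y$ on $\Sigma$,
and put $f=V(Y)$. The orders of the zeroes and poles of $f$ add up to
$2-2g+b$. Around a point of order $l$, the integral of $\alpha_f$ over
$|\zeta|=t$ tends to $l$ as $t\to0$. As $\d\alpha_f=[V]^*\FS$, the
lemma follows from Stokes' Theorem.
\end{proof}

\subsection{Simplifying the zeroes}
\label{s42}

Branch points and tangencies make the zeroes of $f_0$ complicated. We
avoid analysing them by giving $f_0$ some small extra components.

\begin{dfn} Suppose we are given an integer $k(z)\ge1$ for each
$z\in Z$. A smooth map $f:X\to\C^{N'}$ is {\it normalized}, with rates
$k(z)$, if:
\begin{itemize}
\item[(a)] the zero set of $f$ is $\Delta\cup Z$;
\item[(b)] $\d f(v,0)\ne0$ whenever $(p,p)\in\Delta$ and
$0\ne v\in T_p\Sigma_1$; and
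\item[(c)] each $z\in Z$ is the centre of holomorphic coordinates
$(\zeta,\eta)$ on $X$ in which
$c\bigl(|\zeta|^{k(z)}+|\eta|\bigr)\le|f|\le
c'\bigl(|\zeta|^{k(z)}+|\eta|\bigr)$.
\end{itemize}
\label{normal}
\end{dfn}

Choose positive area forms on $\Sigma_1$ and $\Sigma_2$, equal if the
curves are the same, and let $\kappa_0$ be the sum of their pull-backs
to $X$.

\begin{prop} Choose integers $1\le k(z)\le\mu(z)$ for $z\in Z$. Then
for all small\/ $\epsilon>0$ there is a normalized map
$f:X\to\C^{N'}$, with rates $k(z)$, which satisfies \eqref{e6} with\/
$\kappa+\epsilon\kappa_0$ in place of\/ $\kappa$.
\label{augment}
\end{prop}

\begin{proof} Let $Z'$ be the finite set of $(p,p)\in\Delta$ with
$Q_p>1$. We define a holomorphic function $F_z$ near each
$z\in Z\cup Z'$.

If $z=(p,q)\in Z$, choose coordinates $\zeta$ at $p$ and $\zeta'$ at
$q$ for which \eqref{e2} holds with $k=k(z)$. Put $\eta=\zeta-\zeta'$
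and $F_z=(\zeta^k,\eta)$. As $u_2$ is Lipschitz, \eqref{e2} implies
\begin{equation}
|f_0|\le c\bigl(|\zeta|^k+|\eta|\bigr)\quad\text{near $z$.}
\label{e7}
\end{equation}
If $z=(p,p)\in Z'$, let $\zeta,\zeta'$ be the same holomorphic
coordinate at $p$ on the two factors, and put $F_z=\zeta-\zeta'$.

Choose smooth functions $\chi_z$ equal to 1 near $z$, with small,
disjoint supports, such that ${\rm supp}\,\chi_z$ misses $\Delta$ when
$z\in Z$. Then
\begin{equation}
|F_z|\le c|f_0|\quad\text{on ${\rm supp}\,\d\chi_z$.}
\label{e8}
\end{equation}
For $z\in Z$ this holds because $f_0$ has no zeroes on this compact
set. For $z\in Z'$, the only zeroes of $f_0$ on the set are points of
$\Delta$ at which $u_1$ is an immersion. Near these,
$|f_0|\ge|u_1(\zeta)-u_1(\zeta')|\ge c|\zeta-\zeta'|$, so \eqref{e8}
again follows by compactness.

Let $f$ have components $f_0$ and $\epsilon\chi_zF_z$ for
$z\in Z\cup Z'$. Every $\chi_zF_z$ vanishes on $\Delta\cup Z$, which
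gives (a) of Definition \ref{normal}. Part (b) holds for $f_0$ outside
$Z'$, and for $F_z$ at $z\in Z'$. Part (c) follows from \eqref{e7}.
Finally $\db(\chi_zF_z)=F_z\,\db\chi_z$, so \eqref{e8} gives
\[
|\db f(\xi)|^2\le|f_0|^2\bigl(\pi A\kappa+c\,\epsilon^2\kappa_0\bigr)
(\xi,j\xi),
\]
with $c$ independent of $\epsilon$. As $|f_0|\le|f|$, this proves the
proposition when $c\,\epsilon\le\pi A$.
\end{proof}

\subsection{Integration by parts}
\label{s43}

In the next proposition $\kappa$ may be any sum
$\kappa_1+\kappa_2$ of pull-backs of 2-forms from $\Sigma_1$ and
$\Sigma_2$. We write $a_i=\int_{\Sigma_i}\kappa_i$.

\begin{prop} Let\/ $f:X\to\C^{N'}$ be normalized, with rates $k(z)$,
and satisfy \eqref{e6}.
\begin{itemize}
\item[{\rm(a)}] If\/ $\Delta=\emptyset$, then
$\sum_{z\in Z}k(z)\le2A^2a_1a_2$.
\item[{\rm(b)}] If\/ $\Sigma_1=\Sigma_2=\Sigma$ has genus $g$, $\Delta$
is the diagonal and\/ $a_1=a_2=a$, then
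$2g+\sum_{z\in Z}k(z)\le2(Aa-1)^2$.
\end{itemize}
\label{stokes}
\end{prop}

\begin{proof} Write $\alpha=\alpha_f$ and $\beta=A\kappa+\d\alpha$. As
$\kappa$ is closed,
\begin{equation}
\beta\wedge\beta=A^2\kappa\wedge\kappa+\d\Psi,\quad\text{where}\quad
\Psi=\alpha\wedge(2A\kappa+\d\alpha).
\label{e9}
\end{equation}
Also $\int_X\kappa\wedge\kappa=2a_1a_2$. We compute the boundary terms
of $\Psi$ along $\Delta$ and at $Z$.

First suppose $\Delta\ne\emptyset$. In a holomorphic coordinate on
$\Sigma$, write points near $\Delta$ as
$(\zeta+re^{i\vartheta},\zeta)$. Allowing $r=0$ defines the oriented
blow-up $\hat X$ of $X$ along $\Delta$. This is a compact manifold
whose boundary is the circle bundle of $T\Sigma$. Put $V(v)=\d f(v,0)$
along $\Delta$. Since $\db f=0$ where $f=0$, the map $V$ is complex
linear on each fibre, and it has no zeroes by Definition
\ref{normal}(b). So $f=rf_1$, where $f_1$ is smooth and nonzero up to
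$r=0$, and $f_1=e^{i\vartheta}V$ at $r=0$ in the local trivialization.
Hence $\alpha=\alpha_{f_1}$ extends smoothly to $\partial\hat X$, where
\begin{equation}
\alpha=\frac{\d\vartheta}{2\pi}+\alpha_V,\qquad
\d\alpha=[V]^*\FS,\qquad\kappa=\kappa|_\Delta.
\label{e10}
\end{equation}
Here the forms on the right, other than $\d\vartheta$, are pulled back
from $\Sigma$. The outward normal is $-\partial/\partial r$, so
$\partial\hat X$ is oriented by $-\d\vartheta$ wedged with an area form
of $\Sigma$. Integrating over the fibres and using Lemma \ref{gauss}
with $b=0$ gives
\begin{equation}
\int_{\partial\hat X}\Psi=-\int_\Sigma
\bigl(2A\kappa|_\Delta+[V]^*\FS\bigr)=-(4Aa+2g-2).
\label{e11}
\end{equation}
If $\Delta=\emptyset$ we put $\hat X=X$.

Next let $z\in Z$ and $k=k(z)$. In the coordinates of Definition
\ref{normal}(c), set $B_t(z)=\{|\zeta|^{2k}+|\eta|^2<t^{2k}\}$. By
Lemma \ref{rescale}, $t^{-k}f(t\zeta,t^k\eta)$ converges smoothly to
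$f^0=\zeta^ke+\eta e'$. The lower bound in Definition \ref{normal}(c)
shows that $e,e'$ are linearly independent. The pull-back of $\kappa$
by the dilation $(\zeta,\eta)\mapsto(t\zeta,t^k\eta)$ tends to zero,
and $\alpha$ does not see the factor $t^{-k}$. Therefore
\begin{equation}
\lim_{t\to0}\int_{\partial B_t(z)}\Psi=
\int_{\partial B_1(z)}\alpha_{f^0}\wedge\d\alpha_{f^0}=k.
\label{e12}
\end{equation}
To see the last equality, write $f^0$ as the composition of
$(\zeta,\eta)\mapsto(\zeta^k,\eta)$, which maps $\partial B_1(z)$ to
$\Sph^3$ with degree $k$, and an injective complex linear map
$L:\C^2\to\C^{N'}$. The form $\alpha_L$ has integral 1 on each Hopf
fibre, and $\d\alpha_L$ is pulled back from a form of integral 1 on
$\CP^1$. So $\int_{\Sph^3}\alpha_L\wedge\d\alpha_L=1$.

Now integrate \eqref{e9} over $\hat X\setminus\bigcup_zB_t(z)$, and let
$t\to0$. By Proposition \ref{positive} and \eqref{e12},
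\[
0\le2A^2a_1a_2+\int_{\partial\hat X}\Psi-\sum_{z\in Z}k(z).
\]
This is (a) when $\Delta=\emptyset$. Otherwise, substituting
\eqref{e11} gives (b).
\end{proof}

\section{The Castelnuovo and B\'ezout inequalities}
\label{s5}

Here is our main result. The invariants $\delta,b$ and $I$ are those of
Definition \ref{rates}.

\begin{thm} Let\/ $(M,J,h)$ be a compact almost Hermitian manifold,
and\/ $A$ an admissible constant, which exists by Proposition
\ref{error}.
\begin{itemize}
\item[{\rm(a)}] Every simple curve $u:\Sigma\to M$ of genus $g$ and
area $a$ satisfies
\begin{equation}
g+\delta(u)\le(Aa-1)^2\quad\text{and}\quad
b(u)+2\delta(u)\le2Aa(Aa-1).
\label{e13}
\end{equation}
\item[{\rm(b)}] Any two simple curves $u_1,u_2$ with different images
and areas $a_1,a_2$ satisfy
\begin{equation}
I(u_1,u_2)\le2A^2a_1a_2.
\label{e14}
\end{equation}
\end{itemize}
\label{main}
\end{thm}

\begin{proof} Choose integers $1\le k(z)\le\mu(z)$ for $z\in Z$. Apply
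Proposition \ref{stokes} to the map given by Proposition
\ref{augment}, with the form $\kappa+\epsilon\kappa_0$, and let
$\epsilon\to0$. Taking the supremum over the $k(z)$ proves \eqref{e14}
and the first inequality of \eqref{e13}.

For the second, we use $f_0$ itself. Its derivative along the diagonal
is $V(v)=\d f_0(v,0)=(1-iJ_u)\d u(v)$, which vanishes exactly at the
branch points. Away from these, \eqref{e10} holds for $f_0$. Apply the
inequality $\beta(\xi,j\xi)\ge0$ of Proposition \ref{positive} to
vectors $\xi$ tangent to the curves on which $re^{i\vartheta}$ is
constant, and let $r\to0$. This gives
\begin{equation}
2A\,u^*\omega+[V]^*\FS\ge0
\label{e15}
\end{equation}
away from the branch points.

At a branch point $p$, put $Q=Q_p$ and take a coordinate $\zeta$
centred at $p$. Lemma \ref{rescale} shows that
$f_0(\zeta,0)=(1-iJ_{u(0)})(u(\zeta)-u(0))$ has leading Taylor term
$\zeta^Qe$, with $e\ne0$. Differentiating, we get
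$t^{1-Q}V(t\zeta)\to Q\zeta^{Q-1}e$ in $C^\infty_{\rm loc}$. So Lemma
\ref{gauss} applies with $b=b(u)$, and integrating \eqref{e15} yields
$b(u)\le2g-2+2Aa$. Adding twice the first inequality of \eqref{e13}
completes the proof.
\end{proof}

In the symplectic setting this gives a bound in each homology class.

\begin{cor} Let\/ $(M,\Omega)$ be a compact symplectic manifold, and\/
$J$ any almost complex structure tamed by $\Omega$. Then there is $A>0$
such that every simple $J$-holomorphic curve in a class $B\in H_2(M)$
has genus at most\/ $(A\,[\Omega]\cdot B-1)^2$. The same $A$ can be
used for all\/ $J$ in a compact family.
\label{symplectic}
\end{cor}

\begin{proof} The metric $h$ with $|v|_h^2=\Omega(v,Jv)$ is
$J$-invariant, and a curve in the class $B$ has area $[\Omega]\cdot B$.
Now use Theorem \ref{main} and Proposition \ref{error}.
\end{proof}

The quadratic growth in Theorem \ref{main} cannot be improved. A smooth
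curve of degree $d$ in $\CP^2$ has area proportional to $d$ and genus
$\frac12(d-1)(d-2)$, and generic curves of degrees $d_1,d_2$ meet in
$d_1d_2$ points. The theorem is also global in an essential way. If $P$
is a polynomial with many simple zeroes in the unit disc, then for
small $\epsilon$ the curve $w^2=\epsilon P(z)$ in the unit bidisc has
area close to $2\pi$ and large genus.

\section{Applications to calibrated geometry}
\label{s6}

We return to the problem of \S\ref{s1} in \S\ref{s61}, and treat
minimal Lagrangian surfaces in \S\ref{s62}.

\subsection{Singularities of special Lagrangian and associative
3-folds}
\label{s61}

We allow cones with multiplicities and with singular links, since
general tangent cones have both. Uniqueness of tangent cones with
immersed links has recently been studied by Li \cite{Li}.

\begin{thm} Let\/ $C$ be a nonzero SL cone in $\C^3$, or associative
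cone in $\R^7$, which is an integral current without boundary, of
density $\Theta$.
\begin{itemize}
\item[{\rm(a)}] The link of\/ $C$ has at most\/ $\Theta$ components,
and the sum of their genera is at most\/ $(4\Theta-1)^2$.
\item[{\rm(b)}] Away from $0$, the support of\/ $C$ is an embedded
submanifold except along at most\/ $32\Theta^2$ rays.
\item[{\rm(c)}] Let\/ $C'$ be another such cone, of density $\Theta'$,
whose link has no component in common with that of\/ $C$. Then $C$
and\/ $C'$ meet in at most\/ $32\Theta\Theta'$ rays. At a common smooth
point, the links have order of contact at most\/ $32\Theta\Theta'$.
\end{itemize}
\label{cones}
\end{thm}

\begin{proof} Let $u_i$ be the components given by Theorem \ref{links},
with genera $g_i$ and areas $a_i=4\pi\Theta_i$. Then $\Theta_i\ge1$ and
$\sum_i\Theta_i\le\Theta$. By Proposition \ref{error} we may take
$A=1/\pi$, so that $Aa_i=4\Theta_i$. Theorem \ref{main}(a) gives
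\[
\sum_ig_i\le\sum_i(4\Theta_i-1)^2\le(4\Theta-1)^2,
\]
which proves (a). A singular point of the support of the link is a
branch point or double point of some $u_i$, or lies on two components.
So the number of them is at most
\[
\sum_i\bigl(b(u_i)+\delta(u_i)\bigr)+\sum_{i<l}I(u_i,u_l)
\le32\sum_i\Theta_i^2+32\sum_{i<l}\Theta_i\Theta_l\le32\Theta^2.
\]
This proves (b). For (c), sum \eqref{e14} over pairs of components, and
use Proposition \ref{improve} to bound the order of contact by the
rate.
\end{proof}

In particular, an SL cone with smooth connected link and density at
most $\Lambda$ is determined, among such cones, by a jet of its link at
one point, of order depending only on $\Lambda$.

\begin{cor} Let\/ $Y$ be a compact almost Calabi--Yau $3$-fold, in the
sense of\/ {\rm\cite[\S 3.2]{Joyc}}, and fix $B\in H_3(Y,{\mathbb Z})$.
Then the number of components, the total genus and the number of
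singular points of the link are bounded, uniformly over all tangent
cones to all SL integral cycles in the class $B$. In particular, only
finitely many diffeomorphism types of link occur among SL\/ $3$-folds
with conical singularities in the class $B$.

The same holds for associative cycles in a compact\/ $7$-manifold with
a closed\/ $G_2$-structure.
\label{class}
\end{cor}

\begin{proof} These cycles are calibrated, in the SL case for the
conformally rescaled metric of \cite[\S 3.2]{Joyc}. So their mass is
determined by $B$. The monotonicity formula then bounds their density
at every point in terms of $Y$ and $B$. Their tangent cones are SL or
associative cones without boundary \cite[Th.~6.2]{Joyc}, of the same
density, and Theorem \ref{cones} applies.
\end{proof}

\subsection{Minimal Lagrangian surfaces}
\label{s62}

Minimal Lagrangian surfaces in $\CP^2$ lift to links of SL cones. A
similar lift exists for every K\"ahler surface.

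\begin{cor} Let\/ $Y$ be a compact K\"ahler surface. Then there is
$A>0$ such that every compact, connected, oriented, immersed minimal
Lagrangian surface in $Y$ which is somewhere injective, of genus $g$
and area $a$, satisfies $g\le(Aa-1)^2$.
\label{lagrangian}
\end{cor}

\begin{proof} Let $P\to Y$ be the circle bundle of $(2,0)$-forms
$\Omega$ whose real part has comass one. The Levi-Civita connection
identifies the horizontal space at $\Omega$ with a tangent space of
$Y$, on which $\Re\Omega$ is the K\"ahler form of an orthogonal complex
structure. Extend this to an almost Hermitian structure on
$M=P\times\Sph^1$, by declaring the two circle directions to span an
orthogonal complex line.

An oriented Lagrangian surface $\Sigma$ has a canonical lift to $P$,
given by the unique $\Omega$ which restricts to its area form. This
lift is horizontal exactly when $\Sigma$ is minimal \cite{Brya}. It is
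then a curve in $M$ of the same area. It is somewhere injective, and
hence simple, so Theorem \ref{main} applies.
\end{proof}

Finally we mention what the method does not give. It uses the complex
structure of $\Sigma\times\Sigma$, and says nothing about SL cones in
$\C^m$ for $m\ge4$. Corollary \ref{class} bounds the complexity of each
singular point of an SL 3-fold, but not the number of singular points,
nor the topology of the 3-fold itself. We also do not know whether the
exponent 2 in Theorem \ref{cones}(a) is optimal for SL cones.

\end{document}
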